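# Lifting commutative group schemes to characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moduli stack of finite locally free commutative group schemes is a flat local complete intersection over $\mathbb Z$. In particular, such a group scheme over an arbitrary ring lifts to a torsion-free ring. We also show that the deformation ring of a proper commutative group scheme is a flat complete intersection, and that every commutative algebraic group over an algebraically closed field of characteristic $p$ is the reduction of a proper group in characteristic zero.

## 1. Introduction

Let $G$ be a flat commutative group scheme over a ring $R$. A *lift of $G$ to characteristic zero* consists of a torsion-free ring $\widetilde R$ surjecting onto $R$ and a flat commutative group scheme over $\widetilde R$ whose base change to $R$ is $G$. When $R$ is a field of characteristic $p$, two classical theorems provide such lifts. Oort and Mumford [OM68] constructed them for finite groups, and Norman and Oort [NO80], completing a program of Mumford, did so for abelian varieties. Such statements are delicate: $\alpha_p$ does not lift to the Witt vectors, and the noncommutative group $\alpha_p\rtimes\mu_p$ does not lift at all.

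These theorems leave two questions. The first concerns the base. The Oort–Mumford theorem says that no irreducible component of the moduli stack of finite commutative group schemes lies in characteristic $p$. It does not exclude $p$-torsion in the structure sheaf, so it does not decide whether a group scheme over a ring such as $k[t]/(t^m)$ lifts. The second concerns the group. A commutative algebraic group is built from finite groups, tori, unipotent groups and abelian varieties, but lifts of the pieces do not by themselves give a lift of the extension.

We answer both questions positively. To our knowledge, neither had been settled.

### Finite group schemes over a general base

Let $\mathcal M_n$ be the stack of finite locally free commutative group schemes of order $n$. For $n=p$, the classification of Tate and Oort [TO70] presents $\mathcal M_p\otimes\mathbb Z_p$ as the quotient of the hypersurface $ab=p$ by $\mathbb G_m$. Some special classes of groups are known to have smooth moduli, notably truncated Barsotti–Tate groups [Ill85] and, over $\mathbb F_p$, the $n$-smooth groups of [KoM24]. Madapusi and Mondal [MM25] recently classified all finite locally free commutative $p$-groups over $p$-adic bases by perfect $F$-gauges. Our first result describes the local structure of the whole stack.

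**Theorem A (3.1, 3.5).** *The stack $\mathcal M_n$ is flat over $\mathbb Z$, and its fibres are local complete intersections of pure dimension zero. It is reduced, with one irreducible component for each abelian group of order $n$.*

*The irreducible components of $\mathcal M_n\otimes\mathbb F_p$ are indexed by the pairs $(M,L)$ of finite abelian groups such that $L$ is a $p$-group and $|M|\,|L|=n$. The component indexed by $(M,L)$ has multiplicity $|M\otimes L|$.*

No prime is excluded, and the exponent of the groups is unrestricted. Flatness answers the first question.

**Corollary B (3.6).** *Every finite locally free commutative group scheme over a ring $R$ lifts to a finite locally free commutative group scheme over a reduced torsion-free ring $\widetilde R$. If $R$ is a domain, then $\widetilde R$ can be chosen to be a domain.*

### Proper group schemes

Proper commutative group schemes include both finite groups and abelian varieties. The reduced identity component of such a group need not extend to a given deformation; see [DN26] for a recent study of this phenomenon. Nevertheless, the local part of Theorem A persists.

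**Theorem C (5.1).** *Let $G$ be a proper commutative group scheme over an algebraically closed field $k$ of characteristic $p$. Its miniversal deformation ring is a complete intersection, flat over $W(k)$.*

### Arbitrary algebraic groups

Families of unipotent groups were studied by Weisfeiler and Dolgachev [WD74]. Sekiguchi and Suwa [SS94] showed that the groups of truncated Witt vectors are reductions of tori in characteristic zero. Kunyavskiĭ and Sansuc [KS01] investigated which commutative unipotent groups arise from Néron models of tori and abelian varieties over $p$-adic fields. If one allows all flat models, and the residue field is algebraically closed, then every commutative group occurs.

**Theorem D (6.1).** *Let $G$ be a commutative group scheme of finite type over an algebraically closed field $k$ of characteristic $p$. There exist a finite extension $K$ of $W(k)[1/p]$ and a flat, separated, commutative $\mathcal O_K$-group scheme $\mathcal G$ of finite type, with special fibre $G$ and proper generic fibre. If $G$ is affine, one can instead choose $\mathcal G$ affine, with generic fibre of multiplicative type.*

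The group $G$ need not be smooth or connected. When it is both, the construction exhibits $G$ as the special fibre of a smooth model of an abelian variety in characteristic zero. We make no assertion about Néron models.

### Outline of the main arguments

The proof of Theorem A compares a number of equations with a dimension, as Mumford and Norman–Oort did for polarized abelian varieties. Write a finite group $G$ as the kernel of an isogeny $f\colon A\to B$ of $g$-dimensional abelian varieties. The deformations of $f$ are cut out by $g^2$ equations in $2g^2$ variables. We show that every deformation of $G$ comes from one of $f$, and that the map between the two deformation problems is formally smooth of relative dimension $g^2$. The equations and $p$ therefore form a regular sequence as soon as $\mathcal M_n\otimes\mathbb F_p$ has dimension at most zero.

Oort and Mumford argue by deforming groups within characteristic $p$. We bound the dimension by counting Dieudonné modules over finite fields, so their theorem is not used. The count is a twisted form of the classical enumeration of finite modules over a two-dimensional regular local ring [Lus55, FF60]; compare also [EL99].

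Along the way we find that the deformation ring of an isogeny is a flat complete intersection. For elliptic curves, flatness is due to Katz and Mazur [KM85, §6.8]. Spaces of $p$-isogenies have been studied in connection with congruence relations, for example in [Wed00], and S. Y. Lee and K. Madapusi have announced a general theory of them. We claim no priority for this intermediate statement. Theorem C is reduced to it by passing to the generic points of the deformation space.

For Theorem D, we first lift the reduced identity component of $G$. Using congruences between dilatations, we then change the generic fibre without changing the special one, making it first semi-abelian and then abelian. Finally, we lift the finite quotient of $G$ by Corollary B and lift the extension class. The obstructions to lifting extensions disappear by a theorem of Ribeiro and Rosengarten [RR25]: the group $\operatorname{Ext}^2(A,M)$ vanishes for an abelian scheme $A$ over a ring and any module $M$.

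## 2. The infinitesimal tools

From now on, all group schemes are commutative, and extension groups are those of abelian fppf sheaves. We write $k$ for an algebraically closed field of characteristic $p>0$ and $W$ for its ring of Witt vectors. Let $\mathsf{Art}$ be the category of artinian local $W$-algebras with residue field $k$. A *small extension* is a surjection $R'\to R$ in $\mathsf{Art}$ whose kernel, always denoted by $I$, is killed by the maximal ideal.

Two standard facts about a base in $\mathsf{Art}$ will be used without comment. The quotient of a flat group scheme of finite type by a flat closed subgroup is a flat group scheme. A morphism between flat schemes of finite type is flat, smooth, a closed immersion, or an isomorphism as soon as its special fibre is.

**Proposition 2.1** ([RR25, Thm. 3.1, Cors. 3.5 and 3.6, Thm. 4.1]). *Let $A$ be an abelian scheme over a ring $R$, with group law $m$.*

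1. *For an affine group scheme $H$, the group $\operatorname{Ext}^1_R(A,H)$ is identified with the group of classes $c\in \mathrm H^1(A,H)$ such that $m^*c=\operatorname{pr}_1^*c+\operatorname{pr}_2^*c$. In particular,*
$$\operatorname{Ext}^1_R(A,\mathbb G_m)=A^\vee(R)\qquad\text{and}\qquad\operatorname{Ext}^1_R(A,\mathbb G_a)=\mathrm H^1(A,\mathcal O_A).$$
2. *For every $R$-module $M$, we have $\operatorname{Ext}^2_R(A,M)=0$.*

**Proposition 2.2.** *Let $R'\to R$ be a small extension. Let $A$ be an abelian scheme and $H$ a smooth group scheme over $R'$. Then $\operatorname{Ext}^1_{R'}(A,H)\to\operatorname{Ext}^1_R(A_R,H_R)$ is surjective.*

*Proof.* We adapt the proof of [RR25, Lem. 4.5], which concerns $H=\mathbb G_m$. By [RR25, Cor. 2.10], we may work on big étale sites. Let $i\colon\operatorname{Spec}R\to\operatorname{Spec}R'$ be the closed immersion. The map $H\to i_*H_R$ is surjective by smoothness; call its kernel $\mathscr K$. The functor $i_*$ is exact [Stacks, Tag 04C4], so there is an exact sequence
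$$\operatorname{Ext}^1_{R'}(A,H)\to\operatorname{Ext}^1_R(A_R,H_R)\to\operatorname{Ext}^2_{R'}(A,\mathscr K).$$

For an $R'$-algebra $T$, we have $\mathscr K(T)=\operatorname{Lie}(H)\otimes_{R'}IT$. Thus the natural map from the quasi-coherent sheaf $M=\operatorname{Lie}(H)\otimes_{R'}I$ to $\mathscr K$ is an isomorphism on flat $R'$-schemes. It therefore induces isomorphisms on the étale cohomology of all powers of $A$. The Breen–Deligne spectral sequence [RR25, Prop. 2.8] computes $\operatorname{Ext}^*(A,-)$ from these cohomology groups. Hence $\operatorname{Ext}^2_{R'}(A,\mathscr K)\simeq\operatorname{Ext}^2_{R'}(A,M)=0$. ∎

The kernel of a small extension carries the nilpotent divided powers given by $\gamma_j=0$ for $j\ge2$. This gives the following form of [Mes72, Ch. V, §1].

**Proposition 2.3** (Grothendieck–Messing). *Let $R'\to R$ be a small extension. To an abelian scheme $A$ over $R$ of relative dimension $a$, one can attach covariantly a free $R'$-module $\mathbb D(A)$ of rank $2a$ lifting $\mathrm H_1^{\mathrm{dR}}(A/R)$, with the following properties.*

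*Lifts $A'$ of $A$ to $R'$ correspond to direct summands $\operatorname{Fil}_{A'}\subset\mathbb D(A)$ lifting the Hodge filtration $\operatorname{Fil}_A$, which has rank $a$. A homomorphism $A\to B$ lifts to $A'\to B'$, necessarily uniquely, if and only if it carries $\operatorname{Fil}_{A'}$ into $\operatorname{Fil}_{B'}$. These constructions are compatible with replacing $R'$ by a quotient lying over $R$.*

We use this to compare deformations of a group with deformations of a resolution of it.

**Lemma 2.4.** *A proper flat group scheme $G$ over $R\in\mathsf{Art}$ is the kernel of a faithfully flat homomorphism of abelian schemes.*

*Proof.* For finite $G$, this is Raynaud's theorem [BBM82, Thm. 3.1.1]. In general, let $A_0$ be the reduced identity component of $G_k$, and lift it to an abelian scheme $A$ over $R$. Multiplication by the order of $G_k/A_0$ defines a finite faithfully flat homomorphism $h\colon G_k\to A_0$.

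There is a power $p^s$ that kills the kernel of the surjection $A(T)\to A(T\otimes_Rk)$ for every $R$-algebra $T$. Following Drinfeld [Kat81, §1.1], send $x\in G(T)$ to $p^s$ times any lift of $h(x_k)$. This defines a homomorphism $G\to A$ lifting $p^sh$, so it is faithfully flat with finite flat kernel $N$.

Embed $N$ in an abelian scheme $C$. The pushout $(G\times C)/N$ is an extension of $A$ by $C$, hence an abelian scheme, and $G$ is the kernel of its projection onto $C/N$. ∎

**Proposition 2.5.** *Let $R'\to R$ be a small extension, and let $G'$ be a proper flat group scheme over $R'$ with reduction $G$. Consider an exact sequence*
$$0\to G\to A\to B\to0,$$
*where $A$ and $B$ are abelian schemes over $R$ of relative dimensions $a$ and $b$. Then it lifts to an exact sequence $0\to G'\to A'\to B'\to0$ with $A'$ and $B'$ abelian schemes.*

*If $R=k$, $R'=k\oplus I$ and $G'=G\otimes_kR'$, then the set of isomorphism classes of such lifts is identified with $I^{ab}$, functorially in $I$.*

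Isomorphisms of lifts are required to be the identity on $G'$ and modulo $I$.

*Proof.* By Lemma 2.4, choose an exact sequence $0\to G'\to C'\to D'\to0$ with $C'$ and $D'$ abelian schemes. Write $C,D$ for their reductions and $c,d$ for their relative dimensions, so that $c-d=a-b$. Form the pushout $E=(A\times C)/G$. It is an abelian scheme with exact sequences
$$0\to C\to E\to B\to0\qquad\text{and}\qquad0\to A\to E\to D\to0.$$

The lifts in the statement correspond to lifts $C'\to E'\to D'$ of the diagram $C\to E\to D$, with $C'$ and $D'$ fixed. In one direction, take $E'=(A'\times C')/G'$. In the other, take $A'=\ker(E'\to D')$ and $B'=E'/C'$. Since homomorphisms have at most one lift, the composite $C'\to D'$ is the given one, and so the kernel of $A'\to B'$ is $G'$. The two constructions are mutually inverse because the comparison maps are isomorphisms modulo $I$.

De Rham homology is exact on short exact sequences of abelian schemes. By Nakayama's lemma, $\mathbb D(C)\to\mathbb D(E)$ is therefore split injective and $\mathbb D(E)\to\mathbb D(D)$ is surjective. Let $P\subset\mathbb D(E)$ be the inverse image of $\operatorname{Fil}_{D'}$. It is a direct summand of rank $2a+d$, and it contains $\operatorname{Fil}_{C'}$ as a direct summand.

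By Proposition 2.3, the lifts $E'$ correspond to direct summands lifting $\operatorname{Fil}_E$ and satisfying
$$\operatorname{Fil}_{C'}\subset\operatorname{Fil}_{E'}\subset P.$$
Equivalently, they correspond to lifts of the rank $b$ summand $\operatorname{Fil}_E/\operatorname{Fil}_C$ to the free module $P/\operatorname{Fil}_{C'}$, which has rank $2a+d-c=a+b$. The Grassmannian of such summands is smooth of relative dimension $ab$. This proves the first assertion, and the second follows by choosing $C'\to D'$ to be defined over $k$. ∎

Let $f\colon A\to B$ be a homomorphism of abelian varieties over $k$, of dimensions $a$ and $b$. Deformations of the pair $(A,B)$ are pro-represented by a power series ring $P$ over $W$ in $a^2+b^2$ variables. The condition that $f$ lifts is closed, since the Hom functor of two abelian schemes is representable and unramified. Thus deformations of $f$ are pro-represented by a quotient $R_f=P/J$.

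**Proposition 2.6.** *The ideal $J$ is generated by $ab$ elements.*

*Proof.* Let $\mathfrak m$ be the maximal ideal of $P$, and consider the small extension
$$R'=P/(\mathfrak mJ+\mathfrak m^s)\longrightarrow R=P/(J+\mathfrak m^s).$$
For large $s$, its kernel $I$ is $J/\mathfrak mJ$ by the Artin–Rees lemma. Let $A'$ and $B'$ be the universal deformations over $R'$. The lift of $f$ over $R$ induces a map $\operatorname{Fil}_{A'}\to\mathbb D(B'_R)/\operatorname{Fil}_{B'}$, given by a $b\times a$ matrix with entries in $I$. Modulo these entries, $f$ lifts by Proposition 2.3. By the definition of $J$, they generate $I$, and Nakayama's lemma concludes. ∎

**Remark 2.7.** Proposition 2.3 also holds for $p$-divisible groups [Mes72, Thm. V.1.6], with the same ranks when the height is twice the dimension. The locus where an isogeny lifts is again closed [RZ96, Prop. 2.9]. The proofs of Propositions 2.5 and 2.6 therefore apply, with $a=b=g$, to isogenies of $p$-divisible groups of dimension $g$ and height $2g$. In Proposition 2.5, one takes for $C'$ the $p$-divisible group of an abelian scheme containing $G'$. This variant is needed only for Section 5.

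## 3. Moduli of finite group schemes

Let $X_n$ be the functor sending a ring $R$ to the set of commutative and cocommutative Hopf algebra structures on the module $R^n$. The axioms are polynomial equations in the structure constants, so $X_n$ is an affine scheme of finite type over $\mathbb Z$. Changing the basis gives an action of $\mathrm{GL}_n$, and $\mathcal M_n=[X_n/\mathrm{GL}_n]$.

**Theorem 3.1.** *The scheme $X_n$ is reduced and flat over $\mathbb Z$. Its fibres are local complete intersections of pure dimension $n^2$.*

The proof rests on two lemmas. For $x\in X_n(k)$, let $O_x$ be the completed local ring of $X_n\otimes W$ at $x$.

**Lemma 3.2.** *Let $f$ be an isogeny of $g$-dimensional abelian varieties over $k$, or of $p$-divisible groups of dimension $g$ and height $2g$. If its kernel is the group scheme $G$ defined by $x\in X_n(k)$, then there is an isomorphism of $W$-algebras*
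$$R_f[[z_1,\dots,z_{n^2}]]\simeq O_x[[y_1,\dots,y_{g^2}]].$$

*Proof.* Consider deformations of $f$ together with a basis of the Hopf algebra of the kernel, lifting the basis given by $x$. This functor is pro-represented by $S=R_f[[z_1,\dots,z_{n^2}]]$, and taking structure constants defines a map $O_x\to S$.

The first assertion of Proposition 2.5 says that this map is formally smooth, so $S$ is a power series ring over $O_x$. Its relative tangent space consists of the deformations of $f$ over $k[\varepsilon]/(\varepsilon^2)$ whose kernel is identified with the constant deformation of $G$. By the second assertion, this space has dimension $g^2$. ∎

A finite group scheme over a perfect field is canonically the product of an étale group, a connected group with étale dual, and a connected group with connected dual. We call it *ordinary* if the last factor is trivial. Equivalently, the kernels of Frobenius and Verschiebung on $G^{(p)}$ intersect trivially, so this is an open condition. The next lemma is proved in Section 4.

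**Lemma 3.3.** *The scheme $X_n\otimes\mathbb F_p$ has dimension at most $n^2$, and its non-ordinary locus has dimension at most $n^2-1$.*

**Proposition 3.4.** *For $f$ as in Lemma 3.2, the ring $R_f$ is a complete intersection, flat over $W$, and $\dim R_f/pR_f=g^2$.*

*Proof.* Lemmas 3.2 and 3.3 give $\dim R_f/pR_f\le g^2$. By Proposition 2.6,
$$R_f=W[[t_1,\dots,t_{2g^2}]]/(e_1,\dots,e_{g^2}).$$
The ideal $(e_1,\dots,e_{g^2},p)$ thus has height at least $g^2+1$ in a regular local ring. Its $g^2+1$ generators form a regular sequence, which proves all three assertions. ∎

*Proof of Theorem 3.1.* A closed point of $X_n$ has finite residue field, so it is the image of some $x\in X_n(\overline{\mathbb F}_p)$. By Lemma 2.4, the corresponding group is the kernel of an isogeny. Lemma 3.2 and Proposition 3.4 show that $O_x$ is flat over $W$ and that $O_x/pO_x$ is a complete intersection of dimension $n^2$. Thus $X_n\to\operatorname{Spec}\mathbb Z$ is syntomic of relative dimension $n^2$ at every closed point. This condition is open, so it holds everywhere.

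Over a $\mathbb Q$-algebra, finite locally free group schemes are étale. Hence $\mathcal M_n\otimes\mathbb Q$ is the disjoint union of the stacks $\mathsf B\operatorname{Aut}(M)$, where $M$ runs over the abelian groups of order $n$. In particular, $X_n\otimes\mathbb Q$ is smooth. By flatness, $\mathcal O(X_n)$ embeds in $\mathcal O(X_n)\otimes\mathbb Q$, and is therefore reduced. ∎

For a finite abelian group $L$, we write $L^D$ for the Cartier dual of the associated constant group scheme.

**Proposition 3.5.** *The irreducible components of $X_n$ correspond to the abelian groups of order $n$. Those of $X_n\otimes\mathbb F_p$ are the closures of the orbits of the groups $M\times L^D$, where $M$ is a finite abelian group, $L$ is a finite abelian $p$-group, and $|M|\,|L|=n$. Such a component has multiplicity $|M\otimes L|$.*

*Proof.* The first assertion follows from flatness and the description of $\mathcal M_n\otimes\mathbb Q$. The groups $M\times L^D$ are exactly the ordinary groups of order $n$ over $k$. They are defined over $\mathbb F_p$ and have finitely many automorphisms, so their orbits have dimension $n^2$. The complement of these orbits has smaller dimension by Lemma 3.3. Since the fibre is equidimensional, the second assertion follows.

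Write $M=\prod_{i=1}^g\mathbb Z/m_i$ and $L=\prod_{i=1}^g\mathbb Z/l_i$, allowing trivial factors. Let $E$ be an ordinary elliptic curve over $k$, and let $f$ be the product of the isogenies from $E$ with kernels $\mathbb Z/m_i\times\mu_{l_i}$. Let $u_{ij}$ and $v_{ij}$ be Serre–Tate coordinates for the source and the target. For suitable bases of the Tate modules, $f$ lifts precisely when
$$u_{ij}^{l_j}=v_{ij}^{m_i}\qquad\text{for all }i,j$$
by [Kat81, Thm. 2.1]. A monomial change of coordinates gives
$$\operatorname{Spf}R_f\simeq\prod_{i,j}\left(\widehat{\mathbb G}_m\times\mu_{\gcd(m_i,l_j)}\right).$$
The special fibre has multiplicity $\prod_{i,j}\gcd(m_i,l_j)=|M\otimes L|$, and Lemma 3.2 transfers this to $X_n$. ∎

**Corollary 3.6.** *Let $G$ be a finite locally free group scheme over a ring $R$. In each case below, $G$ lifts to a finite locally free group scheme along a surjection $\widetilde R\to R$ of the indicated kind.*

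1. *For arbitrary $R$, the ring $\widetilde R$ can be chosen reduced and torsion-free.*
2. *If $R$ is a domain, $\widetilde R$ can be chosen to be a domain of characteristic zero.*
3. *If $R$ is artinian local with perfect residue field $\kappa$ of characteristic $p$, then $\widetilde R$ can be chosen to be a complete intersection local ring, finite and flat over $W(\kappa)$.*

*Proof.* After decomposing $R$ as a finite product, we may assume that $G$ has constant order $n$. Write $\mathcal O(G)$ as the image of an idempotent $s\times s$ matrix. The idempotents of rank $n$ form a smooth affine $\mathbb Z$-scheme $Y=\mathrm{GL}_s/(\mathrm{GL}_n\times\mathrm{GL}_{s-n})$. Commutative and cocommutative Hopf structures on the image of the universal idempotent form an affine $Y$-scheme $X'$, which is isomorphic to $Y\times X_n$ locally on $Y$.

By Theorem 3.1, the ring $\mathcal O(X')$ is reduced and torsion-free, and $G$ is obtained by base change along a map $\mathcal O(X')\to R$. Adjoining polynomial variables makes this map surjective, which proves (1). For (2), divide by a minimal prime contained in the kernel.

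For (3), choose a basis of $\mathcal O(G)$. We obtain a surjection $P\to R$, where $P$ is a power series ring over a completed local ring of $X_n\otimes W(\kappa)$. Its kernel is primary to the maximal ideal, so it contains elements $x_1,\dots,x_d$ such that $x_1,\dots,x_d,p$ is a system of parameters. This sequence is regular because $P$ is a complete intersection. Take $\widetilde R=P/(x_1,\dots,x_d)$. ∎

**Remark 3.7.** The stack $\mathcal M_n$ is not normal in general. At $\mathbb Z/p\times\mu_p$, the proof of Proposition 3.5 gives the local equation $\zeta^p=1$. The branch $\zeta=1$ has generic group $(\mathbb Z/p)^2$, and the other branch has generic group $\mathbb Z/p^2$.

## 4. Proof of Lemma 3.3

Let $q$ be a power of $p$, and let $D$ be the Dieudonné ring of $\mathbb F_q$. It is generated over $W(\mathbb F_q)$ by $F$ and $V$, subject to
$$FV=VF=p,\qquad Fa=\sigma(a)F,\qquad aV=V\sigma(a).$$
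We have $VD=DV$, and $\overline D=D/VD$ is the twisted polynomial ring $\mathbb F_q[F]$.

Call a left $D$-module *nilpotent* if it is finite and both $F$ and $V$ act nilpotently on it. A nilpotent module of length $\ell$ has $q^\ell$ elements. By Dieudonné theory [DG70, Ch. V, §1], these modules correspond contravariantly to connected group schemes of order $p^\ell$ with connected dual. All implied constants in this section are independent of $q$.

**Lemma 4.1.** *Fix $r\ge1$ and $\ell\ge m\ge0$. The number of submodules $L\subset D^r$ such that $M=D^r/L$ is nilpotent of length $\ell$, and $M/VM$ has length $m$, is $O(q^{r\ell-m})$.*

*Proof.* First consider a submodule of $\overline D^r$ with nilpotent quotient of length $c$. A left ideal of $\overline D$ containing a power of $F$ is generated by a power of $F$. The submodule thus has a triangular basis with diagonal entries $F^{c_1},\dots,F^{c_r}$, where $\sum c_j=c$. The $j-1$ entries above $F^{c_j}$ can be reduced modulo $F^{c_j}$. Such a submodule is therefore free of rank $r$, and the number of them is
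$$O(q^{(r-1)c}).\tag{$*$}$$

We now argue by induction on $\ell$. The case $\ell=0$ is clear. If $\ell>0$, then $m>0$, since $V$ is nilpotent on $M$. Define
$$L'=\{x\in D^r:Vx\in L\}\qquad\text{and}\qquad L''=\{x\in D^r:Vx\in L'\}.$$
These are submodules, and $L\subset L'\subset L''$. Multiplication by $V$ is a semilinear bijection from $M'=D^r/L'$ onto $VM$, so $M'$ is nilpotent of length $\ell-m$. Let $m'$ be the length of $M'/VM'$. The same argument shows that $D^r/L''$ has length $\ell-m-m'$, so $L''/L'$ has $q^{m'}$ elements.

Fix $m'$, which takes boundedly many values. By induction, there are $O(q^{r(\ell-m)-m'})$ possibilities for $L'$. The images $\overline L\subset\overline{L'}$ in $\overline D^r$ have colengths $m$ and $m'$. Since $\overline{L'}$ is free of rank $r$, the estimate $(*)$ leaves $O(q^{(r-1)(m-m')})$ possibilities for $\overline L$ once $L'$ is chosen.

Finally, fix $L'$ and a basis of $\overline L$. The module $L$ is generated by $L\cap VD^r=VL'$ together with lifts $x_1,\dots,x_r\in L$ of this basis. Each $x_i$ belongs to $L'$ and has prescribed image in $\overline D^r$, so it lies in a prescribed coset of $L'\cap VD^r=VL''$. Only its class modulo $VL'$ matters. This leaves at most $q^{rm'}$ possibilities for $L$.

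The three exponents add up to
$$r(\ell-m)-m'+(r-1)(m-m')+rm'=r\ell-m.\qquad∎$$

**Lemma 4.2.** *For $\ell\ge1$, we have $\sum_M|\operatorname{Aut}M|^{-1}=O(q^{-1})$, where $M$ runs over the isomorphism classes of nilpotent modules of length $\ell$.*

*Proof.* There are $q^{\ell^2}$ homomorphisms $D^\ell\to M$. Such a map is surjective if and only if it surjects onto $M/(FM+VM)$, an $\mathbb F_q$-vector space of dimension at most $\ell$. The proportion of surjections is thus at least $\prod_{i\ge1}(1-q^{-i})>1/4$.

Two surjections have the same kernel exactly when they differ by an automorphism of $M$. Hence at least $q^{\ell^2}/(4|\operatorname{Aut}M|)$ submodules of $D^\ell$ have quotient isomorphic to $M$. By Lemma 4.1, with $r=\ell$ and $m\ge1$, the total number of these submodules as $M$ varies is $O(q^{\ell^2-1})$. ∎

*Proof of Lemma 3.3.* The orbit–stabilizer formula gives
$$|X_n(\mathbb F_q)|=|\mathrm{GL}_n(\mathbb F_q)|\sum_G\frac1{|\operatorname{Aut}G|},$$
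where $G$ runs over the isomorphism classes of group schemes of order $n$ over $\mathbb F_q$. An étale group over $\mathbb F_q$ is a finite abelian group with an automorphism. The number of ordinary groups of order dividing $n$ is therefore bounded independently of $q$.

The canonical decomposition and Lemma 4.2 now show that the sum is $O(1)$, and that the non-ordinary groups contribute $O(q^{-1})$. Thus $X_n$ has $O(q^{n^2})$ points over $\mathbb F_q$, of which $O(q^{n^2-1})$ are non-ordinary. The Lang–Weil estimates give the two dimension bounds. ∎

## 5. Deformations of proper group schemes

We now pass from isogenies to arbitrary surjections of abelian varieties. Their universal deformations need not be algebraizable, so the dimension is bounded using $p$-divisible groups.

**Theorem 5.1.** *Let $G$ be a proper group scheme over $k$. Its deformation functor on $\mathsf{Art}$ has a miniversal ring $R_G$, which is a complete intersection and is flat over $W$.*

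**Lemma 5.2.** *Let $f\colon A\to B$ be a surjection of abelian varieties over $k$, of dimensions $a$ and $b$. Then $\dim R_f/pR_f\le a^2+b^2-ab$.*

*Proof.* Put $N=a^2+b^2$, and let $P=k[[t_1,\dots,t_N]]$ be the base of the universal deformation of $(A,B)$ in characteristic $p$. The associated $p$-divisible groups $X$ and $Y$ algebraize over $\operatorname{Spec}P$, because their finite levels do. Let $S$ be an integral quotient of $R_f/pR_f$, with dimension $e$ and fraction field $K$. We must bound $e$.

The universal deformation of $f$ gives a homomorphism $\varphi\colon X_S\to Y_S$. On the closed fibre, its dual $\varphi^\vee$ has finite kernel. By semicontinuity of the orders of the groups $\ker(\varphi^\vee[p^j])$, the same holds over $K$. Dividing $Y_K^\vee$ by this kernel and dualizing, we factor $\varphi_K$ as
$$X_K\longrightarrow Z\longrightarrow Y_K,$$
where the first map is surjective with $p$-divisible kernel and the second is an isogeny.

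Let $Q$ be the deformation ring, in characteristic $p$, of this diagram over an algebraic closure $\overline K$. The corresponding ring for the isogeny $Z_{\overline K}\to Y_{\overline K}$ has dimension $b^2$ by Proposition 3.4. Once $Z$ has been lifted along a small extension, lifting $X\to Z$ amounts to lifting a summand of rank $a$ inside the inverse image of the Hodge filtration of $Z$. That inverse image is free of rank $2a-b$. Hence $Q$ is a power series ring in $a(a-b)$ variables over the deformation ring of the isogeny, and
$$\dim Q=b^2+a(a-b).$$

It remains to show that $e\le\dim Q$. Let $\widehat P$ and $\widehat K$ be the completions of $\overline K\otimes_kP$ and $\overline K\otimes_kK$ along the kernels of their multiplication maps to $\overline K$. The rings $P$ and $K$ have $p$-bases with $N$ and $e$ elements. Thus $\widehat P$ and $\widehat K$ are power series rings over $\overline K$ in $N$ and $e$ variables, with cotangent spaces $\Omega^1_P\otimes_P\overline K$ and $\Omega^1_K\otimes_K\overline K$. In particular, $\widehat P\to\widehat K$ is surjective.

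The Kodaira–Spencer map of $(X,Y)$ is a map between free $P$-modules of rank $N$. It is an isomorphism at the closed point by the Serre–Tate theorem, and hence everywhere. Consequently, $\widehat P$ is the universal deformation ring of $(X_{\overline K},Y_{\overline K})$ in characteristic $p$. Pulling back $X_K\to Z\to Y_K$ along $K\to\widehat K$ shows that the surjection $\widehat P\to\widehat K$ factors through $Q$. Therefore $e\le\dim Q$. ∎

*Proof of Theorem 5.1.* By Lemma 2.4, write $G$ as the kernel of a surjection $f\colon A\to B$. Proposition 2.6 and Lemma 5.2 show, as in Proposition 3.4, that the $ab$ equations defining $R_f$ form a regular sequence together with $p$. So $R_f$ is a flat complete intersection.

By Proposition 2.5, taking kernels is a formally smooth morphism from deformations of $f$ to deformations of $G$. The latter functor therefore has a finite-dimensional tangent space. It satisfies Schlessinger's gluing conditions, since flat group schemes glue along fibre products in $\mathsf{Art}$ in which one map is surjective. Hence $R_G$ exists, and the versal ring $R_f$ is a power series ring over it. Both properties descend to $R_G$. ∎

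## 6. Lifts of algebraic groups

In this section, $K$ is a finite extension of $W[1/p]$, which we enlarge when necessary, and $\pi$ is a uniformizer of $\mathcal O_K$. For an $\mathcal O_K$-scheme $\mathcal X$ and an integer $N\ge1$, we write $\mathcal X_N$ for its reduction modulo $\pi^N$.

**Theorem 6.1.** *Let $G$ be a group scheme of finite type over $k$. For a suitable $K$, it is the special fibre of a flat separated $\mathcal O_K$-group scheme of finite type with proper generic fibre. If $G$ is affine, it is also the special fibre of a flat affine $\mathcal O_K$-group scheme of finite type whose generic fibre is of multiplicative type.*

By a *smooth model* we mean a smooth separated $\mathcal O_K$-group scheme of finite type with connected fibres. A *modification* is a homomorphism of smooth models that is an isomorphism over $K$.

The first of our four lemmas transports modifications along congruences. It combines the factorization into dilatations of Waterhouse and Weisfeiler [WW80] with an observation of Chai and Yu [CY01, §4].

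**Lemma 6.2.** *Let $\varphi\colon\mathcal H\to\mathcal P$ be a modification, and let $\delta$ be the length of the cokernel of $\operatorname{Lie}(\varphi)$. Let $\mathcal Q$ be a smooth model with an isomorphism of groups $\mathcal Q_N\simeq\mathcal P_N$ for some $N>\delta$. Then there is an affine modification $\mathcal H'\to\mathcal Q$ with $\mathcal H'_k\simeq\mathcal H_k$.*

*Proof.* We use induction on $\delta$. The image $Z$ of $\varphi_k$ is a smooth connected subgroup of $\mathcal P_k$; let $c$ be its codimension. If $c=0$, then $\varphi$ is faithfully flat by the fibrewise criterion. Its kernel is flat and separated with trivial generic fibre, hence trivial. So $\varphi$ is an isomorphism, and we take $\mathcal H'=\mathcal Q$.

Suppose that $c>0$, and let $\mathcal P^Z\to\mathcal P$ be the dilatation along $Z$ [BLR90, §3.2]. Near a point of $Z$, choose functions $t_1,\dots,t_c$, forming part of a system of étale coordinates, such that $Z$ is defined by $\pi=t_1=\dots=t_c=0$. The dilatation is obtained by adjoining variables $y_i$ with $\pi y_i=t_i$. It is therefore an affine modification, and the cokernel on Lie algebras has length $c$.

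By the universal property, $\varphi$ factors through a modification $\mathcal H\to\mathcal P^Z$ with invariant $\delta-c$. View $Z$ also as a subgroup of $\mathcal Q_k$. Since $N-1>\delta-c\ge0$, it suffices to construct an isomorphism
$$(\mathcal Q^Z)_{N-1}\simeq(\mathcal P^Z)_{N-1}.$$

Let $T$ be a flat $\mathcal O_K/\pi^N$-scheme, and let $h\colon T\to\mathcal P$ be a morphism whose special fibre factors through $Z$. The equations $\pi y_i=t_i$ show that $h$ lifts locally to $\mathcal P^Z$. By flatness, two lifts agree modulo $\pi^{N-1}$. They thus glue to a morphism $\widetilde h\colon T_{N-1}\to\mathcal P^Z$, and $h\mapsto\widetilde h$ is additive and functorial in $T$.

Apply this to $T=(\mathcal Q^Z)_N$ and the homomorphism $h\colon T\to\mathcal Q_N\simeq\mathcal P_N$. Additivity and functoriality, applied to $T\times T$, show that $\widetilde h$ is a homomorphism. Exchanging $\mathcal P$ and $\mathcal Q$ gives a map in the opposite direction. The two are mutually inverse by the uniqueness of lifts modulo $\pi^{N-1}$. ∎

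For $\lambda=\pi^N$, let $\mathbb G^{(\lambda)}=\operatorname{Spec}\mathcal O_K[x,(1+\lambda x)^{-1}]$, with group law $x+y+\lambda xy$. This smooth model reduces to $\mathbb G_a$ modulo $\lambda$, and $x\mapsto1+\lambda x$ is a modification $\mathbb G^{(\lambda)}\to\mathbb G_m$.

**Lemma 6.3.** *For an abelian scheme $\mathcal A$ over $\mathcal O_K$, the reduction map*
$$\operatorname{Ext}^1_{\mathcal O_K}(\mathcal A,\mathbb G^{(\lambda)})\to\operatorname{Ext}^1_{\mathcal O_K/\lambda}(\mathcal A_N,\mathbb G_a)$$
*is surjective.*

*Proof.* Let $\mathcal Y$ be $\mathcal A$ or $\mathcal A^2$. On its small étale site, $\mathbb G^{(\lambda)}$ is the kernel of the surjection $\mathcal O_{\mathcal Y}^\times\to\mathcal O_{\mathcal Y_N}^\times$. This map is also surjective on global sections, so $\mathrm H^1(\mathcal Y,\mathbb G^{(\lambda)})$ is the kernel of $\operatorname{Pic}(\mathcal Y)\to\operatorname{Pic}(\mathcal Y_N)$. Proposition 2.1 therefore identifies the source with
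$$\ker\bigl(\mathcal A^\vee(\mathcal O_K)\to\mathcal A^\vee(\mathcal O_K/\lambda)\bigr).$$

The target is $\mathrm H^1(\mathcal A_N,\mathcal O)$. The map $h\mapsto1+\lambda h$ on cocycles identifies it with
$$\ker\bigl(\mathcal A^\vee(\mathcal O_K/\lambda^2)\to\mathcal A^\vee(\mathcal O_K/\lambda)\bigr).$$
Under these identifications, the map in the statement is reduction modulo $\lambda^2$. It is surjective because $\mathcal A^\vee$ is smooth and $\mathcal O_K$ is complete. ∎

The next lemma is a standard application of Mumford's construction.

**Lemma 6.4.** *Let $\mathcal S$ be an extension of a polarized abelian scheme $(\mathcal A,\theta)$ by $\mathbb G_m^r$ over $\mathcal O_K$. After enlarging $K$, there is a smooth model $\mathcal P$ of an abelian variety such that $\mathcal P_N\simeq\mathcal S_N$ for all $N$.*

*Proof.* The extension is given by a homomorphism $c\colon\mathbb Z^r\to\mathcal A^\vee(\mathcal O_K)$. After enlarging $K$, write $c=\theta\circ c^t$ with $c^t\colon\mathbb Z^r\to\mathcal A(\mathcal O_K)$. Pulling back the inverse of the Poincaré bundle along $c^t\times c$ gives a symmetric biextension $\mathscr B$ of $\mathbb Z^r\times\mathbb Z^r$ by $\mathbb G_m$.

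By [FC90, Ch. III, Thm. 7.1 and Cor. 7.2], it suffices to find a symmetric trivialization $\tau$ of $\mathscr B$ over $K$ such that $\tau(y,y)$ has positive valuation for every $y\ne0$. Indeed, these data define a semi-abelian scheme with abelian generic fibre and the same $\pi$-adic completion as $\mathcal S$.

Choose generators of the fibres of $\mathscr B$ over $\mathcal O_K$ at the pairs of basis vectors $(e_i,e_j)$ with $i\le j$. Extend them by symmetry and bilinearity to a trivialization $\tau_0$. Then $\tau(y,z)=\pi^{y\cdot z}\tau_0(y,z)$ has the required properties. ∎

**Lemma 6.5.** *Let $0\to H\to G\to\Gamma\to0$ be an exact sequence over $k$, with $H$ smooth and connected and $\Gamma$ finite. Let $\mathcal H$ be a smooth model with special fibre $H$, and let $\widetilde\Gamma$ be a finite flat lift of $\Gamma$ to $\mathcal O_K$. Then the sequence lifts to an extension $\mathcal G$ of $\widetilde\Gamma$ by $\mathcal H$, whose underlying scheme is $\mathcal H\times\widetilde\Gamma$.*

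*Proof.* Since $\Gamma$ is finite, there is a finite subgroup $\Delta\subset G$ mapping onto it [Bri15, Thm. 1.1]. Put $\Delta_0=\Delta\cap H$, embed $\Delta$ in an abelian variety $A$, and set $C=A/\Delta_0$. Then $\Gamma$ is a subgroup of $C$. The pushout $E=(H\times A)/\Delta_0$ is an extension of $C$ by $H$, and its restriction to $\Gamma$ is $(H\times\Delta)/\Delta_0\simeq G$.

By Proposition 2.5, the embedding $\Gamma\subset C$ lifts to a compatible system of embeddings $\widetilde\Gamma_N\subset C_N$ in abelian schemes over $\mathcal O_K/\pi^N$. By Proposition 2.2, $E$ lifts to a compatible system of extensions of $C_N$ by $\mathcal H_N$. Restricting them gives compatible extensions $G_N$ of $\widetilde\Gamma_N$ by $\mathcal H_N$.

The scheme $\widetilde\Gamma_N$ is a finite disjoint union of strictly henselian local schemes, and $\mathcal H$ is smooth. The torsors $G_N\to\widetilde\Gamma_N$ are therefore trivial and admit compatible sections $s_N$. These define compatible symmetric cocycles
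$$c_N\colon\widetilde\Gamma_N^2\to\mathcal H_N,\qquad c_N(x,y)=s_N(x)+s_N(y)-s_N(x+y).$$

For a finite $\mathcal O_K$-scheme $T$, we have $\mathcal H(T)=\lim\mathcal H(T_N)$, because each connected component of $T$ is local and $\pi$-adically complete. Applying this to $\widetilde\Gamma^2$ and $\widetilde\Gamma^3$, we see that the $c_N$ come from a symmetric cocycle $c\colon\widetilde\Gamma^2\to\mathcal H$. The group law
$$(h,x)+(h',x')=(h+h'+c(x,x'),\,x+x')$$
on $\mathcal H\times\widetilde\Gamma$ defines $\mathcal G$. ∎

*Proof of Theorem 6.1.* Let $H$ be the reduced identity component of $G$. By Chevalley's theorem, it is an extension of an abelian variety $A$ by $\mathbb G_m^t\times U$, where $U$ is smooth, connected and unipotent, say of dimension $d$. By [NO80], $A$ lifts to a polarized abelian scheme $\mathcal A$ over some $\mathcal O_K$. By Proposition 7.1 below, $U$ lifts to a successive extension $\mathcal U$ of copies of $\mathbb G_a$.

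We first show that the map
$$\operatorname{Ext}^1_{\mathcal O_K}(\mathcal A,\mathbb G_m^t\times\mathcal U)\to\operatorname{Ext}^1_k(A,\mathbb G_m^t\times U)$$
is surjective. For coefficients $\mathbb G_m$ or $\mathbb G_a$, this follows from Proposition 2.1(1), since $\mathcal A^\vee$ is smooth and $\mathrm H^1(\mathcal A,\mathcal O)$ commutes with base change. Now write $\mathcal U$ as an extension of $\mathcal U'$ by $\mathbb G_a$, and let $e\in\operatorname{Ext}^1_k(A,U)$. By induction, its image in $\operatorname{Ext}^1_k(A,\mathcal U'_k)$ lifts. By Proposition 2.1(2), this lift comes from a class $\widetilde e$ with coefficients in $\mathcal U$. The difference $e-\widetilde e_k$ comes from $\operatorname{Ext}^1_k(A,\mathbb G_a)$, so it lifts as well.

Thus $H$ is the special fibre of a smooth model $\mathcal E$, which is an extension of $\mathcal A$ by $\mathbb G_m^t\times\mathcal U$. As $K$ has characteristic zero, there is an isomorphism $\mathcal U_K\simeq\mathbb G_{a,K}^d$. After multiplication by a power of $\pi$, it extends to a modification $\mathcal U\to\mathbb G_a^d$. Pushing out gives a modification $\mathcal E\to\mathcal E'$, where $\mathcal E'$ is an extension of $\mathcal A$ by $\mathbb G_m^t\times\mathbb G_a^d$.

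Choose $N$ as in Lemma 6.2 for this modification, and put $\lambda=\pi^N$. By Lemma 6.3, there is an extension $\mathcal Q$ of $\mathcal A$ by $\mathbb G_m^t\times(\mathbb G^{(\lambda)})^d$ with $\mathcal Q_N\simeq\mathcal E'_N$. Lemma 6.2 and a pushout along $\mathbb G^{(\lambda)}\to\mathbb G_m$ yield affine modifications
$$\mathcal H'\to\mathcal Q\to\mathcal S,$$
where $\mathcal H'_k\simeq H$ and $\mathcal S$ is an extension of $\mathcal A$ by $\mathbb G_m^{t+d}$. If $G$ is affine, then $\mathcal A=0$, and $\mathcal H'$ is an affine model of a torus.

Next, enlarge $K$ and choose $\mathcal P$ as in Lemma 6.4. Applying Lemma 6.2 to $\mathcal H'\to\mathcal S$, we obtain a modification $\mathcal H\to\mathcal P$ with $\mathcal H_k\simeq H$. The generic fibre of $\mathcal H$ is an abelian variety.

Finally, Corollary 3.6(3) lifts the finite group $G/H$ to a finite flat local $W$-algebra, and hence to $\mathcal O_K$ after one more enlargement of $K$. Lemma 6.5, applied to $\mathcal H$, gives a lift of $G$ with proper generic fibre. If $G$ is affine, apply it to $\mathcal H'$ instead. The resulting lift is affine, and its generic fibre is a commutative extension of a finite group by a torus in characteristic zero. Such a group is of multiplicative type. ∎

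## 7. Witt vector computations

It remains to supply the lift of the unipotent part used above. The statement is probably known (compare [WD74]), and we include a proof that works for every $p$.

**Proposition 7.1.** *A smooth connected unipotent group $U$ over $k$ is the special fibre of a group scheme $\mathcal U$ over $W$ that is a successive extension of copies of $\mathbb G_a$.*

*Proof.* Let $\mathbb W$ be the group scheme of $p$-typical Witt vectors, with truncations $\mathbb W_s$. We use two facts over $k$ [DG70, Ch. V, §1, no. 2]. Every homomorphism $\mathbb W_s\to\mathbb G_a$ has the form $x\mapsto\sum_ja_jx_0^{p^j}$, and every commutative extension of $\mathbb W_s$ by $\mathbb G_a$ splits after pullback to $\mathbb W_{s+1}$.

By induction on $d=\dim U$, we construct $\mathcal U$ together with a sequence
$$0\to\mathbb W^d\xrightarrow{\ \Phi\ }\mathbb W^d\to\mathcal U\to0$$
that is exact on points with values in any $W$-algebra. For $d=0$ there is nothing to prove. Otherwise, write $U$ as an extension of $U'$ by $\mathbb G_a$, and let $\mathcal U'$ and $\Phi'$ be given by induction.

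The map $\mathbb W_k^{d-1}\to U'$ factors through a truncation. By the second fact, it lifts to a homomorphism $s\colon\mathbb W_k^{d-1}\to U$. Hence $U$ is the pushout of the presentation of $U'$ along $s\circ\Phi'\colon\mathbb W_k^{d-1}\to\mathbb G_a$.

By the first fact, each component of $s\circ\Phi'$ is the zeroth coordinate of an endomorphism $\sum_j[a_j]F^j$ of $\mathbb W_k$. Frobenius and multiplication by Teichmüller representatives are defined over any ring. Lifting the $a_j$ to $W$ therefore gives a homomorphism $\Psi\colon\mathbb W^{d-1}\to\mathbb W$ over $W$ whose zeroth coordinate lifts $s\circ\Phi'$.

Define an injective endomorphism of $\mathbb W^{d-1}\times\mathbb W$ by
$$\Phi(x,y)=(\Phi'x,\ Vy-\Psi x),$$
and let $\mathcal U$ be its cokernel as a functor on $W$-algebras. Since $\mathbb W/V\mathbb W=\mathbb G_a$, this is the pushout of the presentation of $\mathcal U'$ along the zeroth coordinate of $\Psi$. It is thus an extension of $\mathcal U'$ by $\mathbb G_a$ with special fibre $U$. The map $\mathcal U\to\mathcal U'$ is surjective on points and $\mathcal U'$ is affine, so it has a section. Hence $\mathcal U$ is represented by the scheme $\mathcal U'\times\mathbb A^1$. ∎
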